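\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\vp}{\varphi}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}
\title{Integrable Riemannian Billiards and the Generalized Birkhoff Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove the conjecture of Glutsyuk, Izmestiev and Tabachnikov that a convex Riemannian billiard
which is foliated by caustics near its boundary is a Liouville billiard. Counterexamples can be
analytic, with a polynomial integral and with any prescribed finite jet along the boundary, and they
are $C^\infty$-dense among convex billiards. The proof rests on a classification of the analytic
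billiards that have a regular integral near the boundary.
\end{abstract}

\section{Introduction}

A convex billiard is a Riemannian surface bounded by a closed curve $\Gamma$ of positive geodesic
curvature. Its trajectories are geodesics that are reflected at $\Gamma$ with equal angles. A curve is a
\emph{caustic} if every trajectory tangent to it is tangent to it again after reflection. The classical
examples with a foliation by caustics are the Liouville billiards \cite{PT}. They have the metric
\begin{equation}\label{liou}
\bigl(U(w_1)+V(w_2)\bigr)\,(dw_1^2+dw_2^2),
\end{equation}
and $\Gamma$ is a coordinate line. In the Euclidean plane these are the ellipses.

The Birkhoff conjecture \cite{Por} says that the ellipse is the only plane billiard in which a
neighbourhood of the boundary is foliated by closed caustics. Versions of it are known for tables
close to ellipses \cite{ADK,KS} and for centrally symmetric tables \cite{BM22}. Its algebraic version,
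in which an integral polynomial in the momenta is assumed, has been proved on all surfaces of constant
curvature \cite{Bol,BM17,G21}. Glutsyuk, Izmestiev and Tabachnikov \cite{GIT} proved that a curve
with the Poritsky string property on an arbitrary surface is a coordinate line of a metric
(\ref{liou}). This led them to the following generalization.

\medskip\noindent
{\bf Conjecture} \cite{GIT}. \emph{Suppose that an interior neighbourhood of a closed strictly convex
curve $\Gamma$ on a Riemannian surface is foliated by caustics. Then the metric is a Liouville metric
in this neighbourhood, and $\Gamma$ is a coordinate line.}
\medskip

Several weaker forms of integrability do not restrict the metric. Every smooth convex billiard has a
Cantor family of caustics \cite{Laz} and a formal integral along the boundary \cite{Mel,MM}. Non-closed
convex arcs have foliations by caustics \cite{G24}. For geodesic flows without reflection,
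non-Liouville metrics with an integral are known locally \cite{PTs}, on the sphere \cite{Kiy}, and on an
open part of the phase space of a torus \cite{CK}. To our knowledge the conjecture itself has
remained open, even for analytic metrics with a polynomial integral.

We show that it is false, and that a foliation by caustics imposes no condition of finite order on
the metric along $\Gamma$.

Our starting point is the work of Bialy and Mironov \cite{BM11}. They showed that the coefficients of
a polynomial integral satisfy a system of hydrodynamic type, and that the level sets of the integral
give its conservation laws. For a billiard, the curve $\Gamma$ is a closed characteristic of this
system. The Cauchy problem on $\Gamma$ therefore contains an ordinary differential equation along
$\Gamma$, and this equation must have a periodic solution at every distance from $\Gamma$.

Our choice of unknowns for this problem parallels that of Xue and Zhang \cite{XZ}. When they change the independent
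variables of a system $u_t=(\eta\nabla h)_x$ by a linear reciprocal transformation, they also change the
unknowns. The new unknowns are, up to a constant factor, the components of the closed forms
$u\,dx+\eta\nabla h\,dt$ along the new spatial direction. In these unknowns the system is again in
conservation form. We take the caustics as the new spatial curves, and the components of the
conservation laws along them as the new unknowns. The periodicity condition then becomes a linear
constraint that is preserved by the evolution. Our change of variables is not linear, so we do not use
the theorems of \cite{XZ}.

Section \ref{s2} states the results and Section \ref{s3} proves them. Section \ref{s4} contains two
examples, and Section \ref{s5} some final comments.

\section{The main results}\label{s2}

Analytic means real analytic up to and including the boundary. Except in Theorem \ref{t3}, we
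consider germs along $\Gamma$. Let $x\in\R/L\mathbb Z$ be the arc length on $\Gamma$ and let $y$ be the
distance from $\Gamma$. Then
\begin{equation}\label{normal}
g=G(x,y)^2dx^2+dy^2,\qquad G(x,0)=1,\qquad \kappa(x):=-G_y(x,0)>0 .
\end{equation}
More generally, we use orthogonal coordinates
\begin{equation}\label{orth}
g=a(x,t)^2dx^2+b(x,t)^2dt^2,\qquad \Gamma=\{t=0\},\qquad a(x,0)=1,\quad b>0,
\end{equation}
in which the table is $t\ge0$. Write a unit vector as $a^{-1}\cos\vp\,\p_x+b^{-1}\sin\vp\,\p_t$. The
geodesic equations are
\begin{equation}\label{geo}
\dot x=\frac{\cos\vp}{a},\qquad \dot t=\frac{\sin\vp}{b},\qquad
\dot\vp=\frac{a_t\cos\vp-b_x\sin\vp}{ab}.
\end{equation}
An \emph{integral} of the billiard is a function $f(x,t,\vp)$, analytic near the circle $t=\vp=0$, such that
\begin{equation}\label{T}
b\cos\vp\,f_x+a\sin\vp\,f_t+(a_t\cos\vp-b_x\sin\vp)f_\vp=0,\qquad f(x,0,-\vp)=f(x,0,\vp).
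\end{equation}
We call it \emph{regular} if $f_{\vp\vp}(x,0,0)>0$.

Let $\cP_m$ be the space of homogeneous polynomials of degree $m$ in $\cos\vp,\sin\vp$. An integral is
\emph{polynomial of degree $m$} if $f(x,t,\cdot)\in\cP_m$. Equivalently, it is the restriction to unit
vectors of a homogeneous polynomial of degree $m$ in the momenta.

The coordinates (\ref{orth}) are \emph{adapted} to a regular integral $f$ if, for some constant $r$,
\begin{equation}\label{adapt}
f(x,t,0)=r+t,\qquad f_\vp(x,t,0)=0 .
\end{equation}
In that case, for small $\lambda>t$ the equation $f=r+\lambda$ has two small roots $\vp_-<0<\vp_+$. We put
\begin{equation}\label{data}
p_0(x,\lambda)=\cos\vp_\pm\big|_{t=0},\qquad
A(\lambda)=\int_0^\lambda b\,(\sin\vp_+-\sin\vp_-)\big|_{x=0}\,dt .
\end{equation}
The function $p_0$ depends only on $f|_{t=0}$. The function $A$ is the Lazutkin parameter of the curve $t=\lambda$.

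\begin{theorem}\label{t1}
Let $f_0(x,\vp)$ be analytic near $\vp=0$, $L$-periodic in $x$ and even in $\vp$, with $f_0(x,0)=r$ and
$\p_\vp^2f_0(x,0)>0$. Let $\alpha(\lambda)$ be an analytic germ with $\alpha(0)>0$.
\begin{enumerate}
\item[(i)] There is a unique analytic convex billiard (\ref{orth}) with a regular integral $f$ such that
the coordinates are adapted to $f$ and
\[
f|_{t=0}=f_0,\qquad A(\lambda)=\lambda^{3/2}\alpha(\lambda).
\]
Every analytic convex billiard with a regular integral arises in this way.
\item[(ii)] For small $\lambda>0$ the curves $t=\lambda$ are closed strictly convex caustics. The chord
that starts at $x\in\Gamma$ in the positive direction and touches $t=\lambda$ has its endpoint $x'$ and its
length $\ell$ given by
\begin{equation}\label{map}
\int_x^{x'}\p_\lambda p_0(\xi,\lambda)\,d\xi=-A'(\lambda),\qquad
\ell=\int_x^{x'}p_0(\xi,\lambda)\,d\xi+A(\lambda).
\end{equation}
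\item[(iii)] If $f_0(x,\cdot)\in\cP_m$ for all $x$, then $f$ is polynomial of degree $m$.
\end{enumerate}
\end{theorem}

Thus both the invariant curves of the billiard map and the motion on them can be prescribed.
We call a metric \emph{nowhere Liouville} if it cannot be brought to the form (\ref{liou}) on any
nonempty open set.

\begin{theorem}\label{t2}
Let $(g,\Gamma)$ be any analytic convex billiard, and let $N\ge1$. There is an analytic function
$u=O(y^{N+1})$ near $\Gamma$ such that the billiard $(e^{2u}g,\Gamma)$ has a regular polynomial integral,
and an interior neighbourhood of $\Gamma$ is foliated by its caustics. One can require in addition
either that the integral has degree $2N+2$, or that $e^{2u}g$ is nowhere Liouville.
\end{theorem}

In particular the conjecture is false. For instance, $\Gamma$ may be any analytic oval of positive
curvature in the Euclidean plane, with a refractive index $e^u$ that equals $1$ on $\Gamma$ to any given order.

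\begin{theorem}\label{t3}
Let $M$ be a compact smooth surface with boundary, and consider the smooth metrics on $M$ for which
the boundary has positive geodesic curvature. Those with the following property are dense in the
$C^\infty$ topology: in some neighbourhood of the boundary, the billiard is foliated by caustics and
has a regular polynomial integral, and the metric is nowhere Liouville.
\end{theorem}

\begin{remark}
Example \ref{e2} shows that every $m\ge3$ occurs as the least degree of a nonconstant polynomial
integral. It does so even among billiards whose dynamics and marked length spectrum near the boundary
are those of the Euclidean disc.
\end{remark}

\section{Proof of the main results}\label{s3}

We need the first two lemmas for formal objects as well. By a \emph{formal} function we mean a power
series in the variables other than $x$, whose coefficients are analytic $L$-periodic functions of $x$.

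\begin{lemma}\label{l1}
Let $f$ be a regular integral, analytic or formal, of the billiard (\ref{normal}). Then there are
analytic, respectively formal, coordinates adapted to $f$.
\end{lemma}

\begin{proof}
We use (\ref{T}) with $a=G$, $b=1$, $t=y$. On the circle $y=\vp=0$ we have $f_\vp=0$, by evenness. The
terms of order $0$ and $1$ in $\vp$ then give $f_x=0$ and $f_y=\kappa f_{\vp\vp}>0$ on this circle. Let $r$ be
the constant value of $f$ there.

The equation $f_\vp=0$ has a unique solution $\vp_*(x,y)=O(y)$. Put $t=f(x,y,\vp_*)-r$. This function
vanishes on $\Gamma$, and $t_y>0$ there. By (\ref{T}), its level curves have the direction $\vp_*$. Extend $x$
from $\Gamma$ so that it is constant on the orthogonal trajectories of these curves. The new
coordinates have the form (\ref{orth}), the new angle is $\vp-\vp_*$, and (\ref{adapt}) holds.
\end{proof}

We now introduce the new unknowns. In adapted coordinates, the Morse lemma gives a solution
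$\vp=\Phi(x,t,\sigma)$ of the equation $f=r+t+\sigma^2$, with $\Phi(x,t,0)=0$ and $\Phi_\sigma>0$. Thus
$\vp_\pm=\Phi(x,t,\pm\sqrt{\lambda-t})$. The derivative in $t$ at fixed $\lambda=t+\sigma^2$ is
\[
D=\p_t-\frac1{2\sigma}\p_\sigma .
\]
Differentiating $f(x,t,\Phi)=r+t+\sigma^2$, we get $f_x=-f_\vp\Phi_x$ and $f_t=-f_\vp D\Phi$. So the
differential equation in (\ref{T}) is equivalent to the conservation law
\begin{equation}\label{cons}
D(a\cos\Phi)=(b\sin\Phi)_x .
\end{equation}
It says that for every $\lambda$ the forms $\omega_\pm=a\cos\vp_\pm\,dx+b\sin\vp_\pm\,dt$ are closed.

Our main unknown is the density $a\cos\Phi$. We write it as
\begin{equation}\label{qS}
a\cos\Phi=a-\sigma^2q,\qquad\text{so that}\qquad
\sin\Phi=\sigma S,\quad S=\frac{\sqrt{q\,(2a-\sigma^2q)}}{a}.
\end{equation}
Let $(\cdot)^{\ev}$ denote the even part in $\sigma$, and let $(\cdot)^0$ denote the value at $\sigma=0$. Define a
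function $\eta(t,\sigma)$, even in $\sigma$, by
\begin{equation}\label{eta}
\sigma^3\eta(t,\sigma)=2\int_0^\sigma\tau^2\,(bS)^{\ev}(0,\,t+\sigma^2-\tau^2,\,\tau)\,d\tau .
\end{equation}
The substitution $t=\lambda-\tau^2$ in (\ref{data}) shows that $A(\sigma^2)=2\sigma^3\eta(0,\sigma)$. In particular
$A=\lambda^{3/2}\alpha(\lambda)$ with $\alpha(0)>0$, and the initial values are
\begin{equation}\label{init}
a|_{t=0}=1,\qquad q|_{t=0}=\frac{1-p_0(x,\sigma^2)}{\sigma^2},\qquad \eta|_{t=0}=\tfrac12\,\alpha(\sigma^2).
\end{equation}
The last two functions are even in $\sigma$ and positive at $\sigma=0$.

\begin{lemma}\label{l2}
In adapted coordinates, analytic or formal, we have
\begin{align}
b&=\frac{3}{2S^0}\Bigl(\eta^0+\int_0^x (q_\sigma)^0\,dx\Bigr),\label{sb}\\
a_t&=-q^0,\label{sa}\\
q_t&=\sigma^{-2}\Bigl(q-q^0+\tfrac12\sigma q_\sigma-\sigma\,(bS)_x\Bigr),\label{sq}\\
\eta_t&=\sigma^{-2}\Bigl(\tfrac32\eta+\tfrac12\sigma\eta_\sigma-(bS)^{\ev}\big|_{x=0}\Bigr).\label{se}
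\end{align}
Conversely, an analytic solution of this system with the initial values (\ref{init}), for which $a,b,q$
are $L$-periodic, defines a billiard as in Theorem \ref{t1}(i).

The initial values (\ref{init}) modulo $\sigma^{2N+2}$ determine $a$ and $b$ modulo $t^{N+1}$. The full
initial values determine the Taylor series of the solution.
\end{lemma}

\begin{proof}
Substituting (\ref{qS}) into (\ref{cons}) gives
\begin{equation}\label{cons2}
a_t-\sigma^2q_t+q+\tfrac12\sigma q_\sigma-\sigma\,(bS)_x=0 .
\end{equation}
The terms of order $0$ in $\sigma$ give (\ref{sa}), and then (\ref{cons2}) becomes (\ref{sq}). The terms of
order $1$ give $(bS^0)_x=\frac32(q_\sigma)^0$. By (\ref{eta}) we have $bS^0|_{x=0}=\frac32\eta^0$. These two
relations give (\ref{sb}). Finally, since $D(t+\sigma^2)=0$, formula (\ref{eta}) is equivalent to
$D(\sigma^3\eta)=-\sigma(bS)^{\ev}|_{x=0}$, which is (\ref{se}).

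Conversely, given a solution, put $\Phi=\arcsin(\sigma S)$. Near $t=\sigma=0$ we have $a,b,S>0$. So we can
solve $\vp=\Phi$ for $\sigma=\Sigma(x,t,\vp)$ and set $f=r+t+\Sigma^2$. This function is analytic and satisfies
(\ref{adapt}), and $f_{\vp\vp}>0$ at $\vp=0$. Equations (\ref{sa}) and (\ref{sq}) give (\ref{cons}), and hence the
differential equation in (\ref{T}). Equation (\ref{se}) gives (\ref{eta}). So (\ref{init}) yields $f|_{t=0}=f_0$ and the
required function $A$. The boundary is strictly convex because $a_t=-q^0<0$.

For the last assertion we compare coefficients. The coefficient of $t^{i}$ in $b$ and that of $t^{i+1}$
in $a$ are determined by $a$ up to order $t^i$ and by the coefficients of $t^{i'}\sigma^{k'}$ in $q,\eta$ with
$i'\le i$, $k'\le1$. The coefficients of $t^{i+1}\sigma^k$ in $q,\eta$ are determined by $a$ up to order $t^i$ and by
the coefficients with $i'\le i$, $k'\le k+2$. By induction on $i\le N$, the initial values modulo
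$\sigma^{2N+2}$ determine the coefficients of $t^i$ in $a,b$ and those of $t^i\sigma^k$ in $q,\eta$ for
$k\le2(N-i)+1$. Letting $N\to\infty$ determines all coefficients.
\end{proof}

We use the abstract Cauchy--Kovalevskaya theorem of Nirenberg and Nishida \cite{Nir,Nis} in the
following form. Let $X_s$, $0<s\le s_0$, be complex Banach spaces with $X_s\subset X_{s'}$ and
$\|\cdot\|_{s'}\le\|\cdot\|_s$ for $s'<s$. Let $Z_0\in X_{s_0}$. Suppose that for all $s'<s$ a map $F$ is holomorphic
from the ball $\|Z-Z_0\|_s<R$ to $X_{s'}$, and that on this ball
\begin{equation}\label{NN}
\|F(Z)\|_{s'}\le\frac{C}{s-s'},\qquad
\|F(Z)-F(\tilde Z)\|_{s'}\le\frac{C\,\|Z-\tilde Z\|_s}{s-s'},
\end{equation}
with $R$ and $C$ independent of $s,s'$. Then the problem $Z_t=F(Z)$, $Z(0)=Z_0$ has a solution that is
holomorphic for small $|t|$, with values in some $X_s$.

\begin{lemma}\label{l3}
For the data of Theorem \ref{t1}, the problem (\ref{init})--(\ref{se}) has an analytic solution in which
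$a,b,q$ are $L$-periodic in $x$.
\end{lemma}

\begin{proof}
Let $X_s$ be the space of triples $Z=\bigl(a(x),q(x,\sigma),\eta(\sigma)\bigr)$ of bounded holomorphic functions on
\[
|\operatorname{Im}x|<s_0+s,\qquad |\sigma|<s_0+s,
\]
with the supremum norm, subject to three conditions: $a$ and $q$ are $L$-periodic, $\eta$ is even, and
\begin{equation}\label{lin}
\int_0^L\bigl(q(x,\sigma)-q(x,-\sigma)\bigr)\,dx=0 .
\end{equation}
For small $s_0$ the initial value $Z_0$ given by (\ref{init}) lies in $X_{s_0}$, because $q|_{t=0}$ is even.
Choose $s_0$ and $R$ so small that, on the balls $\|Z-Z_0\|_s<R$, the real parts of $a$ and
$q(2a-\sigma^2q)$ are bounded below by a positive constant.

By (\ref{lin}), the function $(q_\sigma)^0$ has zero mean. So the function $b$ defined by (\ref{sb}) is
periodic. The discs have radius at least $s_0$, so $(q_\sigma)^0$ and its primitive are bounded by a
constant times $\|Z\|_s$. Hence $Z\mapsto bS$ is holomorphic, bounded and Lipschitz in the supremum norm
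on the same domain, uniformly in $s$.

Let $F(Z)$ be the right-hand side of (\ref{sa})--(\ref{se}). By (\ref{sb}), the brackets in (\ref{sq}) and
(\ref{se}) vanish to second order at $\sigma=0$. By the maximum principle, division by $\sigma^2$ multiplies
their norms by at most $s_0^{-2}$. The brackets are linear in $q$, $\eta$, $bS$ and their first derivatives.
So the Cauchy estimates give (\ref{NN}).

It remains to check that $F(Z)$ satisfies the three conditions. Periodicity is clear, and so is the
evenness of (\ref{se}). Let $\bar q(\sigma)$ be the mean of $q$ over a period; it is even by (\ref{lin}). The term
$(bS)_x$ has zero mean, so the mean of (\ref{sq}) is
\[
\sigma^{-2}\bigl(\bar q-\bar q(0)+\tfrac12\sigma\bar q_\sigma\bigr).
\]
This is even, as (\ref{lin}) requires.

The theorem of Nirenberg and Nishida now gives a solution. Its Taylor coefficients in $t$ are real
for real $x,\sigma$, so the solution is real.
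\end{proof}

The next lemma is a form of Melrose's interpolating Hamiltonian \cite{Mel,MM}. We include a proof
because we need its coefficients to be analytic.

\begin{lemma}\label{l4}
Every analytic convex billiard has a formal regular integral.
\end{lemma}

\begin{proof}
We use the coordinates (\ref{normal}), and give $\vp$ the weight $1$ and $y$ the weight $2$. The geodesic
vector field is
\[
X=\frac{\cos\vp}{G}\,\p_x+\sin\vp\,\p_y+\frac{G_y}{G}\cos\vp\,\p_\vp
=X_{-1}+\p_x+\dots,\qquad X_{-1}=\vp\,\p_y-\kappa\,\p_\vp ,
\]
where the omitted terms raise the weight. Put $h=y+\vp^2/(2\kappa)$. In the variables $(h,\vp)$ we have
$X_{-1}=-\kappa\,\p_\vp$.

We look for $f=f_2+f_3+\dots$, where $f_k$ has weight $k$ and $f_2=\kappa^{1/3}h$. The series is even in
$\vp$ at $y=0$ exactly when all $f_k$ with odd $k$ vanish at $y=0$.

For a polynomial $P$ of weight $2j$, let $\langle P\rangle$ be its mean over $\vp^2\le2\kappa h$ at fixed $x,h$. It is
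a function of $x$ times $h^j$. We use three facts.
\begin{enumerate}
\item[(a)] $X_{-1}$ maps the polynomials of weight $2j$ onto those of weight $2j-1$, and it annihilates
$c(x)h^j$.
\item[(b)] If $P$ has weight $2j$ and $\langle P\rangle=0$, then $P=X_{-1}Q$, where $Q$ has weight $2j+1$ and
vanishes at $y=0$. Indeed, $P$ is even in $\vp$, so we can take $Q=-\kappa^{-1}\int_0^\vp P\,d\vp$ at fixed $h$.
\item[(c)] With $\p_x$ taken at fixed $y,\vp$, we have
$\langle\p_x(c\,h^j)\rangle=\kappa^{j/3}(c\,\kappa^{-j/3})'\,h^j$. This follows from
$\p_xh=-\kappa'\vp^2/(2\kappa^2)$ and $\langle\vp^2\rangle=2\kappa h/3$.
\end{enumerate}
By (c) we have $\langle\p_xf_2\rangle=0$. So (b) gives $f_3$ such that $X(f_2+f_3)$ has weight at least $3$.

Suppose that $j\ge2$ and that $X(f_2+\dots+f_{2j-1})$ has weight at least $2j-1$. By (a), choose $f_{2j}$ so
as to remove the term of weight $2j-1$. We may still add $c(x)h^j$ to $f_{2j}$. By (c), an analytic
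periodic $c$ can be chosen so that the term of weight $2j$ has mean $\nu\kappa^{j/3}h^j=\nu f_2^{\,j}$, where $\nu$
is a constant. By (b), we can then choose $f_{2j+1}$ so that the finite sum $f=f_2+\dots+f_{2j+1}$ is even at
$y=0$ and satisfies
\[
Xf=\nu f_2^{\,j}+\text{terms of weight}\ge2j+1 .
\]

It remains to show that $\nu=0$. Let $\chi$ be a smooth nonincreasing function, equal to $1$ near $0$ and
to $0$ on $[1,\infty)$. In a small neighbourhood of $y=\vp=0$ in $\{y\ge0\}$, the function $f$ is bounded
below by a positive multiple of $y+\vp^2$. So $\chi(f/\lambda)$ has compact support in this neighbourhood
for small $\lambda>0$. The field $X$ preserves the measure $G\,dx\,dy\,d\vp$. Hence
\[
\frac1\lambda\int\chi'(f/\lambda)\,(Xf)\,G\,dx\,dy\,d\vp=-\int_{y=0}\chi(f/\lambda)\sin\vp\,dx\,d\vp=0,
\]
where the last equality follows from evenness. Replace $(y,\vp)$ by $(\lambda y,\sqrt\lambda\,\vp)$, divide by
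$\lambda^{j+1/2}$ and let $\lambda\to0$. We obtain
\[
\nu\int_{y\ge0}\chi'(f_2)f_2^{\,j}\,dx\,dy\,d\vp=0 .
\]
The integral is negative, so $\nu=0$. This completes the induction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}.}
Existence and uniqueness in (i) follow from Lemmas \ref{l2} and \ref{l3}. The last sentence of (i) follows
from Lemma \ref{l1}.

We turn to (ii). Since $a_t<0$, the curves $t=\lambda$ are strictly convex. By (\ref{geo}), $\dot\vp$ is bounded
above by a negative constant when $t$ and $\vp$ are small. On the part of the level $f=r+\lambda$ with
$t\ge0$ and $\vp$ small, we have $t\le\lambda$ and $\vp=O(\sqrt\lambda)$. Moreover, $t=\lambda$ holds there exactly
when $\vp=0$.

Consider a geodesic that touches $t=\lambda$ in the positive direction. Its angle $\vp$ decreases at a
definite rate, so the geodesic must reach $\Gamma$. The reflection changes the sign of $\vp$ and preserves
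$f$. After that, $t$ increases until $\vp$ has decreased to $0$. At that moment the geodesic touches
$t=\lambda$ again. The opposite direction follows by reversing time. So $t=\lambda$ is a caustic.

The closed forms $\omega_\pm$ are continuous on the annulus $0\le t\le\lambda$. Their restrictions agree on
$t=\lambda$, and both restrict to $p_0\,dx$ on $\Gamma$. By the Stokes formula, the integral defining $A$ has the
same value for every $x$. The length of a chord is the integral of $\omega_+$ over its part before the
tangency plus the integral of $\omega_-$ over its part after the tangency. Deforming these two paths gives
the formula for $\ell$ in (\ref{map}). The first variation of length is
\[
d\ell=p_0(x',\lambda)\,dx'-p_0(x,\lambda)\,dx .
\]
Comparing it with the differential of that formula gives the equation for $x'$.

For (iii), write (\ref{T}) as
\[
f_t=-\cot\vp\,\Bigl(\frac{a_t}{a}f_\vp+\frac ba f_x\Bigr)+\frac{b_x}{a}f_\vp .
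\]
Suppose that the Taylor coefficients of $f$ in $t$ lie in $\cP_m$ up to order $n$. Then the coefficient of
$t^n$ in the bracket lies in $\cP_m$. By (\ref{adapt}) it vanishes at $\vp=0$, so it is $\sin\vp$ times an
element of $\cP_{m-1}$. Hence the coefficient of $t^{n+1}$ in $f$ lies in $\cP_m$. By induction all
coefficients do. Since $\cP_m$ has finite dimension, $f(x,t,\cdot)\in\cP_m$ for small $t$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{t2}.}
Take a formal regular integral $\hat f$ of $g$ from Lemma \ref{l4}, and formal adapted coordinates
$(\hat x,\hat t)$ from Lemma \ref{l1}. Let $\hat a,\hat b,\hat\alpha$ be the corresponding formal series. The series
$\hat f|_\Gamma$ is even in $\vp$ and has no constant term. So there are analytic periodic functions $c_k$ with
\[
f_0:=\sum_{k=1}^{N+1}c_k(x)\sin^{2k}\vp\equiv\hat f|_\Gamma\pmod{\vp^{2N+4}} .
\]
Here $c_1>0$, and $f_0(x,\cdot)\in\cP_{2N+2}$ because $\cos^2\vp+\sin^2\vp=1$. Let $\alpha$ be the Taylor polynomial of
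$\hat\alpha$ of degree $N$.

Apply Theorem \ref{t1} to $f_0$ and $\alpha$. We get an analytic billiard (\ref{orth}) that has a regular
polynomial integral of degree $2N+2$ and is foliated by caustics near $\Gamma$. Its initial values
(\ref{init}) agree with the formal ones modulo $\sigma^{2N+2}$. By Lemma \ref{l2}, we have $a\equiv\hat a$ and
$b\equiv\hat b$ modulo $t^{N+1}$.

Truncate the series $\hat x(x,y)$ and $\hat t(x,y)$ modulo $y^{N+2}$. This gives an analytic diffeomorphism
near $\Gamma$ that is the identity on $\Gamma$. It pulls (\ref{orth}) back to a metric
\[
\tilde g=g+O(y^{N+1}).
\]

Next we make $\tilde g$ conformal to $g$. Let $z$ and $\tilde z$ be the holomorphic coordinates for $g$ and
$\tilde g$ that equal $x$ on $\Gamma$. They solve analytic Cauchy problems $z_y=\mu z_x$ and $\tilde z_y=\tilde\mu\tilde z_x$,
where $\tilde\mu-\mu=O(y^{N+1})$. Hence $\tilde z-z=O(y^{N+2})$. The map $\tilde z^{-1}\circ z$ is conformal from $g$ to
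$\tilde g$, and equals the identity modulo $y^{N+2}$. So it pulls $\tilde g$ back to $e^{2u}g$ with $u=O(y^{N+1})$.
This proves the version with degree $2N+2$.

For the other version we count parameters in jets, as is done for generic metrics in \cite{KM}.
Write $g=\Lambda|dz|^2$. If a metric in this conformal class has the form (\ref{liou}) near a point, its
conformal factor there is
\[
|w'(z)|^2\bigl(U(\operatorname{Re}w)+V(\operatorname{Im}w)\bigr)
\]
with $w$ holomorphic. The $n$-jets of such factors lie in the image $\mathcal L_n$ of a polynomial map
defined on $\R^{4n+4}$. Its arguments are the $n$-jets of $w'$, $U$ and $V$. The set $\mathcal L_n$ is the same at
every point.

On the other hand, let $\psi$ run over the analytic periodic functions. The $n$-jets at $z=0$ of
$\Lambda_1=\Lambda\,(1+y^{N+1}\psi)$ fill an affine space of dimension $(n-N)(n-N+1)/2$. Fix $n>N$ so large that this
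exceeds $4n+4$. Then there are a function $\psi$ and a polynomial $P$ on the space of $n$-jets such that $P$
vanishes on $\mathcal L_n$ but not at the jet of $\Lambda_1$ at $z=0$.

Apply the version already proved to $\Lambda_1|dz|^2$, with $n$ in place of $N$. We obtain a billiard
$\Lambda_2|dz|^2$ with a regular polynomial integral and a foliation by caustics, where
$\Lambda_2=\Lambda_1+O(y^{n+1})$. In particular $\Lambda_2=e^{2u}\Lambda$ with $u=O(y^{N+1})$. The value of $P$ on the $n$-jet of
$\Lambda_2$ is an analytic function on a connected neighbourhood of $\Gamma$, and it is nonzero at $z=0$. It
therefore vanishes on no open set, so the metric is nowhere Liouville. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{t3}.}
Fix a metric $g$ and an integer $N\ge1$. We treat each boundary component separately, and write $g$ in
the form (\ref{normal}) on a collar of it. Approximate $G$ in $C^N$ on this collar by a function that is a
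trigonometric polynomial in $x$ and a polynomial in $y$. Using a fixed cutoff, we obtain a metric $g_1$ on
$M$ that is analytic near the boundary and as close to $g$ in $C^N$ as we wish. The boundary stays
strictly convex.

Let $u$ be given by the nowhere Liouville version of Theorem \ref{t2} for $g_1$. Let $\chi$ be the cutoff
from the proof of Lemma \ref{l4}, and put $u_\delta=\chi(y/\delta)\,u$. Since $u=O(y^{N+1})$, we have
$\|u_\delta\|_{C^N}=O(\delta)$. So the metrics $e^{2u_\delta}g_1$ converge to $g_1$ in $C^N$ as $\delta\to0$. Each of them equals
$e^{2u}g_1$ near the boundary, and therefore has the required property. As $N$ is arbitrary, the theorem
follows. \qed

\section{Two examples}\label{s4}

\begin{example}
The Liouville billiards are the case $m=2$ of Theorem \ref{t1}. Take $f_0=\frac12K_0(x)\sin^2\vp$ with $K_0>0$.
By part (iii) and (\ref{adapt}), the integral has the form $f=t+\frac12K(x,t)\sin^2\vp$. Equation (\ref{T})
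reduces to
\[
K_t=-2,\qquad a_t=-a/K,\qquad bK_x=2b_xK .
\]
Hence, for some positive function $B$,
\[
g=\bigl(K_0(x)-2t\bigr)\Bigl(\frac{dx^2}{K_0(x)}+B(t)^2dt^2\Bigr).
\]
This takes the form (\ref{liou}) after $x$ and $t$ are reparametrized separately.
\end{example}

\begin{example}\label{e2}
Let $m\ge3$, $L=2\pi$ and $0<\varepsilon<1$. Take
\[
f_0=-\cos^m\vp+\varepsilon\sin x\,\sin^2\vp\,\cos^{m-2}\vp .
\]
Then $r=-1$ and $\p_\vp^2f_0(x,0)=m+2\varepsilon\sin x>0$. Put
\[
I(\lambda)=\int_0^{2\pi}p_0(x,\lambda)\,dx,\qquad
\theta=\frac1{I'(\lambda)}\int_0^x\p_\lambda p_0(\xi,\lambda)\,d\xi \pmod 1 .
\]
These are analytic action-angle variables, since $dp_0\wedge dx=dI\wedge d\theta$. By (\ref{map}), the billiard map is
\[
(I,\theta)\mapsto\Bigl(I,\ \theta-\frac{dA}{dI}\Bigr),
\]
and a periodic trajectory with $n$ reflections and $k$ turns has length $kI+nA$.

For the Euclidean unit disc, $I=2\pi\cos\vp$ and $A=2(\sin\vp-\vp\cos\vp)$. So for the disc $A$ is
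$(2\pi-I)^{3/2}$ times a positive analytic function of $I$. We choose for our billiard the same function
$A$ of $I$. Since $I(0)=2\pi$ and $I'(0)<0$, it has the form $\lambda^{3/2}\alpha(\lambda)$ required in Theorem \ref{t1}.

The theorem gives an analytic billiard with a polynomial integral of degree $m$. Near the boundary,
its billiard map is analytically and symplectically conjugate to that of the disc, and corresponding
periodic trajectories have equal lengths.

We claim that every polynomial integral $F$ of degree less than $m$ is constant on unit vectors. On
$\Gamma$ the function $F$ is even in $\vp$, so it is a polynomial $F(x,p)$ of degree less than $m$ in $p=\cos\vp$.
The rotation number $-dA/dI$ is continuous and nonconstant, so it is irrational on infinitely many
level curves of $f_0$. On each of these curves the orbits are dense, so $F$ is constant there.
Comparing the points $x=0$ and $x=\pi/2$, we see that $F(0,p)-F(\pi/2,\tilde p)$ vanishes at infinitely many
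points of the curve
\[
p^m=\tilde p^{\,m-2}\bigl((1+\varepsilon)\tilde p^{\,2}-\varepsilon\bigr).
\]
The right-hand side has a simple root, so this curve is irreducible by Eisenstein's criterion. It has
degree $m$. By B\'ezout's theorem, $F(0,p)-F(\pi/2,\tilde p)$ vanishes identically.

Thus $F(0,p)$ is constant, and $F$ takes this one value on infinitely many level curves of $f_0$. Being
polynomial in $p$, it takes this value on all unit vectors over $\Gamma$. At each point near $\Gamma$, the
geodesics in an open set of directions reach $\Gamma$. Hence $F$ is constant on all unit vectors, and the
claim is proved.

A Liouville billiard has a nonconstant quadratic integral. So each $m\ge3$ gives a counterexample to
the conjecture.
\end{example}

\section{Conclusion}\label{s5}

Near the boundary, an analytic billiard with a regular integral is determined by the restriction of
the integral to the boundary and by the Lazutkin parameters of the caustics. Both can be chosen
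freely. Liouville billiards are the quadratic case of this family, and the polynomial members of the
family realize every finite jet of every analytic convex billiard.

Like the conjecture of \cite{GIT}, our results concern a neighbourhood of the boundary. We have no
lower bound for its width as $N$ grows, and we do not claim integrability in the whole table. The
Birkhoff conjecture for the Euclidean metric is not decided here. Theorem \ref{t2} shows that it becomes
false if the metric is only required to be Euclidean to a finite order along the boundary.

\end{document}
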